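\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Ic{{\mathcal I}}
\def\Nc{{\mathcal N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\title[$\beta$-ensembles of reflection groups]{A block tridiagonal model for the Gaussian $\beta$-ensemble of every finite reflection group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite reflection group and all positive multiplicities, we construct commuting symmetric block tridiagonal matrices, linear in independent Gaussian and $\chi$ variables, whose mean spectral measure is exactly the Gaussian $\beta$-ensemble of the group. The construction is uniform and covers $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ and $H_4$.

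The underlying change of variables shows that the Macdonald-Mehta integral is the reciprocal of a second explicit integral. This leads to an elementary proof of the Macdonald-Mehta-Opdam formula in full generality. We also prove that the direct analogue of the Dumitriu-Edelman model, a random Lax matrix of the generalized Toda lattice, never produces the ensemble in types $D$ and $E$.
\end{abstract}

\maketitle
\tableofcontents

\section{Ensembles of reflection groups and the Macdonald-Mehta-Opdam formula}

Let $W\neq\{1\}$ be a finite reflection group acting on a Euclidean space $V$ of dimension $r$. Its root system $R$ is normalized by $|\alpha|^2=2$, and we write $\alpha(x)=\langle\alpha,x\rangle$. Fix a chamber $C_+$ with positive roots $R_+$, and a $W$-invariant function $\beta:R\to(0,\infty)$. With $\varphi$ the standard Gaussian density on $V$, the Gaussian $\beta$-ensemble of $W$ is the probability measure
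\begin{equation}\label{eq:mu}
\mu_\beta(dx)=\frac1{Z(\beta)}\prod_{\alpha\in R_+}|\alpha(x)|^{\beta_\alpha}\,\varphi(x)\,dx .
\end{equation}
The symmetric group acting on $\R^n$ gives the usual $G\beta E_n$, for which the following is known.

\begin{thm}[Dumitriu and Edelman \cite{DE}]\label{thm:DE}
Consider the symmetric tridiagonal $n\times n$ matrix with independent entries, standard Gaussian on the diagonal and $\chi_{(n-i)\beta}/\sqrt2$ in position $(i,i+1)$. Its eigenvalues follow the $G\beta E_n$. Furthermore $Z(\beta)=\prod_{j=1}^n\Gamma(1+j\beta/2)/\Gamma(1+\beta/2)$.
\end{thm}

Chhaibi \cite{Ch} derived both assertions from the scattering of the Toda flow. The Laguerre model of \cite{DE} takes care of types $B$ and $D$, and dihedral groups can be handled in polar coordinates. For the six remaining irreducible groups, the only matrix models we know of are Gaussian vectors in tangent spaces of symmetric spaces. These give $\beta\in\{1,2\}$ in type $E$, finitely many multiplicities for $F_4$, and nothing for $H_3$ and $H_4$. We give a model for all $W$ and all $\beta$.

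\medskip
{\bf The model.}
Let $\Ic$ be the set of linearly independent subsets of $R_+$, including $\emptyset$. For $S\in\Ic$, let $P_S$ be the orthogonal projection onto $S^\perp$. For $\alpha\in R_+$ outside $\Span S$, put $n_{S,\alpha}=P_S\alpha/|P_S\alpha|$. Given $g\in V$ and positive numbers $(b_\alpha)_{\alpha\in R_+}$, define for each $v\in V$ a symmetric matrix indexed by $\Ic$:
\begin{equation}\label{eq:T}
T(v)_{S,S}=\langle v,P_Sg\rangle,\qquad
T(v)_{S,S\cup\alpha}=T(v)_{S\cup\alpha,S}=b_\alpha\langle v,n_{S,\alpha}\rangle .
\end{equation}
All other entries vanish, so $T(v)$ is block tridiagonal for the grading by $|S|$.

A point $x\in V$ is a \emph{joint eigenvalue} if some $\psi\ne0$ satisfies $T(v)\psi=\langle v,x\rangle\psi$ for all $v$. The \emph{spectral measure} $\sigma_{g,b}$ gives to $x$ the squared norm of the projection of the first basis vector $e_\emptyset$ onto the joint eigenspace of $x$.

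The part played by the Dirichlet distribution in \cite{DE,Ch} will be played by the following probability measure on $(0,\infty)^{R_+}$:
\begin{equation}\label{eq:nu}
\nu_\beta(du)=\frac1{Z^*(\beta)}\,e^{-\frac12|\xi(u)|^2}\prod_{\alpha\in R_+}\frac{u_\alpha^{\beta_\alpha-1}}{\Gamma(\beta_\alpha)}\,du_\alpha,
\qquad \xi(u)=\sum_{\alpha\in R_+}u_\alpha\alpha .
\end{equation}
Pairing $\xi(u)$ with a vector of $C_+$ gives $|\xi(u)|\ge c\sum u_\alpha$ for some $c>0$. Hence the normalizing constant $Z^*(\beta)$ is finite.

\begin{thm}[Main theorem]\label{thm:main}
The matrices $T(v)$ commute. Each open chamber contains exactly one joint eigenvalue, and these $|W|$ points carry the spectral measure.

Let $g$ be a standard Gaussian vector and let $b_\alpha=b_{-\alpha}$ have the law of $\chi_{2\beta_\alpha}/\sqrt2$, with $g$ and the $b_\alpha$, $\alpha\in R_+$, independent. Given $(g,b)$, draw $\Lambda$ according to $\sigma_{g,b}$.
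\begin{enumerate}[(i)]
\item The law of $\Lambda$ is $\mu_\beta$. Equivalently, in an orthonormal basis $v_1,\dots,v_r$, for every measurable $f\geq0$,
$$\int f\,d\mu_\beta=\E\left[f\big(T(v_1),\dots,T(v_r)\big)_{\emptyset,\emptyset}\right].$$
\item Define $w\in W$ by $\Lambda\in wC_+$, and put $U_\alpha=b_{w\alpha}^2/\langle w\alpha,\Lambda\rangle$ for $\alpha\in R_+$. Then $U$ is independent of $\Lambda$ and has law $\nu_\beta$.
\item $Z(\beta)\,Z^*(\beta)=1$.
\end{enumerate}
\end{thm}

In rank one the model is the single matrix $T=\left(\begin{smallmatrix}g&b\\ b&0\end{smallmatrix}\right)$. For example, $\E\,(T^4)_{\emptyset,\emptyset}=\E(g^4+3g^2b^2+b^4)=(\beta+1)(\beta+3)$, which is the fourth moment of $\mu_\beta$.

Assertion (iii) determines the normalizing constants. Let $\ell_\beta(w)$ be the sum of the $\beta_\alpha$ over the $\alpha\in R_+$ that are negative on $wC_+$. We use the classical factorization of the Poincar\'e polynomial \cite{So,Ma72}:
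\begin{equation}\label{eq:poincare}
\sum_{w\in W}q^{\ell_\beta(w)}=\prod_j\frac{1-q^{a_j}}{1-q^{c_j}},\qquad a_j,c_j>0 .
\end{equation}
It is multiplicative over irreducible components, and the following cases cover all of them.
\begin{itemize}
\item For constant $\beta$, the pairs $(a_j,c_j)$ are $(d_j\beta,\beta)$, where $d_1,\dots,d_r$ are the degrees of $W$.
\item For a Weyl group, they are $(\beta_\alpha+h_\alpha,h_\alpha)$, $\alpha\in R_+$. Here $h_\alpha=\sum m_i\beta_{\alpha_i}$ if $\alpha=\sum m_i\alpha_i$ is the expansion in simple roots, in the crystallographic normalization.
\item For $I_2(2m)$ with multiplicities $\beta_1,\beta_2$, they are $(2\beta_1,\beta_1)$, $(2\beta_2,\beta_2)$ and $(m(\beta_1+\beta_2),\beta_1+\beta_2)$.
\end{itemize}

\begin{thm}[The Macdonald-Mehta-Opdam formula and its dual]\label{thm:MMO}
For all $W$ and $\beta$,
$$Z(\beta)=\frac1{Z^*(\beta)}=\prod_j\frac{\Gamma(1+a_j/2)}{\Gamma(1+c_j/2)} .$$
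\end{thm}

The value of $Z(\beta)$ is known. It was conjectured by Macdonald \cite{Ma82} and proved by Opdam \cite{Op89,Op93} with shift operators, together with computer calculations of Garvan for $H_3$ and $H_4$. Etingof \cite{Et} gave a uniform proof for constant $\beta$ through rational Cherednik algebras. Our contribution here is the dual integral and the proof. Besides Theorem \ref{thm:main} and \eqref{eq:poincare}, it needs only complex analysis in one variable.

Theorem \ref{thm:main} does not specialize to the matrix of Theorem \ref{thm:DE} in type $A$. Our matrices are larger, each independent variable may occur in several entries, and a whole configuration is one randomly selected joint eigenvalue. One would first try a more direct extension of \cite{Ch}, since the Toda lattice exists in every Lie type. Our last result rules this out in types $D$ and $E$.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition of the split real Lie algebra with simply-laced root system $R$, with Cartan subspace $V\subset\mathfrak p$. The Toda Lax matrices are
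$$X(p,b)=p+\sum_{i=1}^rb_iE_{\alpha_i},\qquad p\in V,\quad b_i\geq0,$$
where the $\alpha_i$ are the simple roots and $E_\alpha$ is a unit vector of $\mathfrak p\cap(\mathfrak g_\alpha\oplus\mathfrak g_{-\alpha})$. The spectrum $\lambda(X)$ of $X\in\mathfrak p$ is the unique point of $\overline{C_+}$ conjugate to $X$ under $K=\exp\ad\mathfrak k$.

\begin{thm}\label{thm:nogo}
Let $R$ be of type $D_r$ with $r\ge4$, $E_6$, $E_7$ or $E_8$. Let $(p,b)$ have density $\omega(p,b)\prod_ib_i^{s_i-1}$, where $s_i>0$ and $\omega$ is continuous and strictly positive on $V\times[0,\infty)^r$. Then there is no $\beta>0$ for which $\lambda(X(p,b))$ has law $\mu_\beta(\,\cdot\mid C_+)$.
\end{thm}

This covers independent Gaussian and $\chi$ entries with arbitrary scales and degrees of freedom.

\medskip
{\bf Earlier work.}
The deterministic part of our argument has several precedents. The map $\Phi$ of Section \ref{sec:map}, its invertibility on each chamber, and the fact that its inverse Jacobians sum to one are due to Aomoto and Forrester \cite{AF}. They applied this generalization of Boole's identity to classical partition functions of Calogero type. Commuting operators attached to an arrangement, with eigenvectors indexed by critical points and norms given by Hessians, come from Varchenko's work \cite{V06,V11}, and \eqref{eq:T} is an explicit family of this kind with a Gaussian term. Critical points weighted by inverse Hessians also underlie the recent proofs of the polarization and Gaussian product inequalities; see Mart\'inez and Ortega-Moreno \cite{MO} and Ouimet and Greaves \cite{OG}. Choosing a preimage according to Jacobian weights is a standard device in simulation \cite{MSH}. Finally, a reciprocity relation analogous to Proposition \ref{prop:reflection} was obtained for the Selberg integral by Mimachi and Yoshida \cite{MY}, using twisted homology.

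To our knowledge, the exact realization of $\mu_\beta$ in Theorem \ref{thm:main}, the resulting proof of Theorem \ref{thm:MMO}, and Theorem \ref{thm:nogo} are new.

\medskip
{\bf Summary.}
Section \ref{sec:spec} diagonalizes the family $T(v)$ for fixed $g$ and $b$. Randomness enters in Section \ref{sec:main}, where the main theorem is proved. Section \ref{sec:MMO} computes the normalizing constants. Section \ref{sec:toda} treats the Toda lattice and can be read separately.

\section{Spectral theory of the commuting family}\label{sec:spec}

{\bf Notations.}
We put $\gamma_\alpha=b_\alpha^2$. Sums and products over $\alpha$ run over $R_+$ unless otherwise stated. The hyperplanes $\alpha^\perp$ are called mirrors, and a point on no mirror is called regular. For $S\in\Ic$, let $\vol(S)$ be the square root of the Gram determinant of $S$. Thus $\vol(\emptyset)=1$ and $\vol(S\cup\alpha)=\vol(S)\,|P_S\alpha|$. We write $T(v)_{S,S'}=\langle v,T_{S,S'}\rangle$ with $T_{S,S'}\in V$.

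\subsection{Commutation}

\begin{proposition}\label{prop:commute}
For all $v,v'\in V$, we have $T(v)T(v')=T(v')T(v)$.
\end{proposition}

\begin{proof}
We must show that $M_{S,S'}=\sum_{S''}T_{S,S''}\wedge T_{S'',S'}$ vanishes in $\bigwedge^2V$. The matrix $M$ is antisymmetric, and $M_{S,S'}=0$ if $S$ and $S'$ differ by more than two elements. If they differ by one element, then
$$M_{S,S\cup\alpha}=b_\alpha\,(P_Sg-P_{S\cup\alpha}g)\wedge n_{S,\alpha}=0,$$
because $P_S-P_{S\cup\alpha}$ is the projection onto $\R n_{S,\alpha}$.

Now let $\alpha\neq\alpha'$ lie outside $\Span S$. If $S\cup\{\alpha,\alpha'\}$ is dependent, then $n_{S,\alpha'}=\pm n_{S,\alpha}$, so $M_{S\cup\alpha,S\cup\alpha'}=b_\alpha b_{\alpha'}\,n_{S,\alpha}\wedge n_{S,\alpha'}=0$. If it is independent, there are orthonormal vectors $\mathbf i,\mathbf j$ and numbers $c,s$ with $s>0$ and $c^2+s^2=1$ such that
$$n_{S,\alpha}=\mathbf i,\quad n_{S,\alpha'}=c\mathbf i+s\mathbf j,\quad n_{S\cup\alpha,\alpha'}=\mathbf j,\quad n_{S\cup\alpha',\alpha}=s\mathbf i-c\mathbf j .$$
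The two remaining kinds of entries are then
\begin{align*}
M_{S,S\cup\{\alpha,\alpha'\}}&=b_\alpha b_{\alpha'}\big[\mathbf i\wedge\mathbf j+(c\mathbf i+s\mathbf j)\wedge(s\mathbf i-c\mathbf j)\big]=0,\\
M_{S\cup\alpha,S\cup\alpha'}&=b_\alpha b_{\alpha'}\big[\mathbf i\wedge(c\mathbf i+s\mathbf j)+\mathbf j\wedge(s\mathbf i-c\mathbf j)\big]=0 .\qedhere
\end{align*}
\end{proof}

\subsection{The Aomoto-Forrester map}\label{sec:map}
For regular $x$, define
$$\Phi(x)=x-\sum_\alpha\gamma_\alpha\frac{\alpha}{\alpha(x)},\qquad
H(x)=d\Phi(x)=\mathrm{id}+\sum_\alpha\gamma_\alpha\frac{\alpha\otimes\alpha}{\alpha(x)^2}.$$

\begin{proposition}[\cite{AF}]\label{prop:diffeo}
For every open chamber $C$, the map $\Phi:C\to V$ is a diffeomorphism.
\end{proposition}

\begin{proof}
Fix $g\in V$. The function $\frac12|x-g|^2-\sum_\alpha\gamma_\alpha\log|\alpha(x)|$ is strictly convex on $C$, and it tends to $+\infty$ at the boundary and at infinity. Its gradient $\Phi(x)-g$ therefore vanishes exactly once in $C$. So $\Phi$ is bijective, and its differential $H$ is positive definite.
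\end{proof}

We denote by $x_C$ the solution of $\Phi(x)=g$ in $C$. It depends smoothly on $(g,b)$.

\subsection{Joint eigenvalues and the spectral measure}

\begin{proposition}\label{prop:spec}
The regular joint eigenvalues are the points $x_C$. Each is simple, with eigenvector $\psi(x_C)$, where
$$\psi_S(x)=\vol(S)\prod_{\alpha\in S}\frac{b_\alpha}{\alpha(x)} .$$
The spectral measure is the probability measure
\begin{equation}\label{eq:sigma}
\sigma_{g,b}=\sum_C\frac{\delta_{x_C}}{\det H(x_C)} .
\end{equation}
\end{proposition}

\begin{proof}
Row $S$ of the joint eigenvalue equation is the following identity in $V$:
$$\psi_S\,x=\sum_{\alpha\in S}b_\alpha\psi_{S\setminus\alpha}\,n_{S\setminus\alpha,\alpha}
+\psi_S\,P_Sg+\sum_{\alpha\notin\Span S}b_\alpha\psi_{S\cup\alpha}\,n_{S,\alpha}.$$
The first sum lies in $\Span S$, and the other terms on the right lie in $S^\perp$. Pair the identity with each $\alpha\in S$, and also apply $P_S$. As $n_{S\setminus\alpha,\alpha}$ is orthogonal to $S\setminus\alpha$, we obtain the equivalent system
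\begin{align}
\alpha(x)\,\psi_S&=b_\alpha\,|P_{S\setminus\alpha}\alpha|\,\psi_{S\setminus\alpha}\qquad(\alpha\in S),\label{eq:down}\\
\psi_S\,P_S(x-g)&=\sum_{\alpha\notin\Span S}b_\alpha\psi_{S\cup\alpha}\,n_{S,\alpha}.\label{eq:up}
\end{align}

If $\alpha(x)=0$ for some $\alpha$, then \eqref{eq:down} with $S=\{\alpha\}$ gives $\psi_\emptyset=0$. So joint eigenvalues on mirrors have no spectral mass.

If $x$ is regular, the equations \eqref{eq:down} hold exactly when $\psi$ is a multiple of $\psi(x)$. For that vector,
$$b_\alpha\psi_{S\cup\alpha}\,n_{S,\alpha}=\psi_S\,\gamma_\alpha\frac{P_S\alpha}{\alpha(x)},$$
and \eqref{eq:up} becomes $P_S(\Phi(x)-g)=0$. This holds for all $S\in\Ic$ if and only if $\Phi(x)=g$. The first two claims follow, and the mass of $x_C$ is $|\psi(x_C)|^{-2}$.

Let $A$ be the matrix with columns $b_\alpha\alpha/\alpha(x)$. Expanding in principal minors,
$$\det H(x)=\det(\mathrm{id}+AA^{\mathsf T})=\det(\mathrm{id}+A^{\mathsf T}A)=\sum_{S\in\Ic}\psi_S(x)^2 .$$
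This gives \eqref{eq:sigma}. The total mass is $|e_\emptyset|^2=1$, since commuting symmetric matrices have a common orthonormal eigenbasis.
\end{proof}

\begin{rmk}[Matrices of size $|W|$]
Let $D$ be the diagonal matrix with entries $\prod_{\alpha\in S}b_\alpha$. The entries of $D^{-1}T(v)D$ are affine in $(g,\gamma)$. The vectors $D^{-1}\psi(x)$, for $x$ regular, span a space that does not depend on $(g,b)$ and that is graded by $|S|$, by homogeneity. Orlik and Terao \cite{OT} proved that the functions $\prod_{\alpha\in S}\alpha(x)^{-1}$, $S\in\Ic$, span a space whose dimension is the number of chambers. So our space has dimension $|W|$, and the eigenvectors $D^{-1}\psi(x_C)$ form a basis of it. Restricting to it gives non-symmetric block tridiagonal matrices of size $|W|$ whose joint spectrum is exactly $\{x_C\}$.
\end{rmk}

\section{Proof of Theorem \ref{thm:main} via a change of variables}\label{sec:main}

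The deterministic assertions are Propositions \ref{prop:commute} and \ref{prop:spec}. The variables $\gamma_\alpha$ have joint density
$$\pi(\gamma)=\prod_\alpha\frac{\gamma_\alpha^{\beta_\alpha-1}e^{-\gamma_\alpha}}{\Gamma(\beta_\alpha)} .$$
Let $F\geq0$ be measurable. We use \eqref{eq:sigma} and then, for fixed $\gamma$ and $C$, substitute $g=\Phi(x)$ with $x\in C$. The Jacobian cancels the spectral weight:
\begin{align*}
\E\,F(\Lambda,\gamma)
&=\int\pi(\gamma)\,d\gamma\sum_C\int_V\frac{F(x_C,\gamma)}{\det H(x_C)}\,\varphi(g)\,dg\\
&=\int\pi(\gamma)\,d\gamma\sum_C\int_CF(x,\gamma)\,\varphi(\Phi(x))\,dx .
\end{align*}
Hence $(\Lambda,\gamma)$ has density $\varphi(\Phi(x))\,\pi(\gamma)$.

Fix $x\in wC_+$ and put $u_\alpha=\gamma_{w\alpha}/\langle w\alpha,x\rangle>0$. The expression $\gamma_\alpha\alpha/\alpha(x)$ is even in $\alpha$, so we may sum it over $wR_+$ instead of $R_+$. This gives
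$$\Phi(x)=x-w\,\xi(u),\qquad\langle x,w\,\xi(u)\rangle=\sum_\alpha\gamma_\alpha .$$
Expanding $|\Phi(x)|^2$, we find
\begin{equation}\label{eq:square}
\varphi(\Phi(x))\,e^{-\sum_\alpha\gamma_\alpha}=\varphi(x)\,e^{-\frac12|\xi(u)|^2}.
\end{equation}
Since $\beta$ is $W$-invariant, we also have
$$\prod_\alpha\frac{\gamma_\alpha^{\beta_\alpha-1}d\gamma_\alpha}{\Gamma(\beta_\alpha)}
=\prod_\alpha|\alpha(x)|^{\beta_\alpha}\ \prod_\alpha\frac{u_\alpha^{\beta_\alpha-1}du_\alpha}{\Gamma(\beta_\alpha)} .$$
The element $w$ has disappeared from both right-hand sides. The law of $(\Lambda,U)$ is therefore
$$\Big(\prod_\alpha|\alpha(x)|^{\beta_\alpha}\varphi(x)\,dx\Big)\otimes
\Big(e^{-\frac12|\xi(u)|^2}\prod_\alpha\frac{u_\alpha^{\beta_\alpha-1}du_\alpha}{\Gamma(\beta_\alpha)}\Big)
=Z(\beta)Z^*(\beta)\ \mu_\beta\otimes\nu_\beta .$$
Its total mass is one, which proves (iii), and then (i) and (ii). \qed

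\section{Proof of Theorem \ref{thm:MMO} via a reflection formula}\label{sec:MMO}

Fix $\beta$, put $B=\sum_\alpha\beta_\alpha$, and let $\Nc$ be a standard Gaussian variable. We study
$$z(t)=\E\prod_\alpha|\alpha(g)|^{t\beta_\alpha},\qquad z^*(t)=Z^*(t\beta)$$
for complex $t$. H\"older's inequality with exponents $B/\beta_\alpha$ gives
\begin{equation}\label{eq:holder}
|z(t)|\le z(\Re t)\le\E|\sqrt2\,\Nc|^{B\,\Re t},
\end{equation}
and the duplication formula gives
\begin{equation}\label{eq:rankone}
\E|\sqrt2\,\Nc|^{s}=\frac{\Gamma(1+s)}{\Gamma(1+s/2)},\qquad s>-1 .
\end{equation}
So $z$ is holomorphic on $\Re t>-1/B$. The bound $|\xi(u)|\geq c\sum u_\alpha$ shows that $z^*$ is holomorphic on $\Re t>0$, with
\begin{equation}\label{eq:zstar}
|z^*(t)|\le\prod_\alpha\frac1{|\Gamma(t\beta_\alpha)|}\int_0^\infty e^{-c^2u^2/2}\,u^{\beta_\alpha\Re t-1}\,du .
\end{equation}
By Theorem \ref{thm:main}(iii) and analytic continuation,
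\begin{equation}\label{eq:dual}
z(t)\,z^*(t)=1\qquad(\Re t>0).
\end{equation}
In particular, \emph{$z$ has no zero in the right half-plane}. The proof rests on this fact.

\subsection{The reflection formula}

\begin{proposition}\label{prop:reflection}
Let $\Pi(t)=|W|^{-1}\sum_{w}e^{i\pi t(B/2-\ell_\beta(w))}$. Then
$$z(t)\,z(-t)\,\Pi(t)=1\qquad(|\Re t|<1/B).$$
\end{proposition}

\begin{proof}
Take $0<t<1/B$. Insert the factor $e^{-\eps\sum u_\alpha}$ in the integral defining $z^*(t)$, and write $e^{-|\xi|^2/2}=\E\,e^{i\langle\xi,g\rangle}$. Monotone convergence and Fubini's theorem give
$$z^*(t)=\lim_{\eps\downarrow0}\E\prod_\alpha\big(\eps-i\alpha(g)\big)^{-t\beta_\alpha},$$
with principal branches. The integrand is dominated by $\prod|\alpha(g)|^{-t\beta_\alpha}$, which is integrable by \eqref{eq:holder}. For $g\in wC_+$ it converges to
$$e^{i\pi t(B/2-\ell_\beta(w))}\prod_\alpha|\alpha(g)|^{-t\beta_\alpha}.$$
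All chambers contribute equally to $z(-t)$, so $z^*(t)=\Pi(t)z(-t)$. We conclude by \eqref{eq:dual} and analytic continuation.
\end{proof}

\subsection{Identification of the product}
Letting $q\to1$ and $q\to\infty$ in \eqref{eq:poincare} gives $\prod_ja_j/c_j=|W|$ and $\sum_j(a_j-c_j)=B$. Put
$$G(t)=\prod_j\frac{\Gamma(1+ta_j/2)}{\Gamma(1+tc_j/2)} .$$
We use \eqref{eq:poincare} with $q^a=e^{-i\pi ta}$, and then $\Gamma(1+x)\Gamma(1-x)=\pi x/\sin\pi x$:
$$\Pi(t)=\prod_j\frac{c_j\sin(\pi ta_j/2)}{a_j\sin(\pi tc_j/2)}=\frac1{G(t)G(-t)} .$$

Choose $0<\eta<1/B$ such that $G$ has no zero or pole in $\Re t>-\eta$, and put $f=z/G$ there. By Proposition \ref{prop:reflection}, $f(t)f(-t)=1$ for $|\Re t|<\eta$. So $f$ has no zero in this strip, and by \eqref{eq:dual} it has none in $\Re t>0$. The rule $f(t)=1/f(-t)$ therefore extends $f$ to an entire function without zeros.

Call a function \emph{moderate} on a set if its modulus is at most $\exp(A(1+|t|)^{3/2})$ there, for some constant $A$. On $\Re t\ge0$, the functions $G$ and $1/G$ are moderate by Stirling's formula, and $z$ is moderate by \eqref{eq:holder} and \eqref{eq:rankone}. So is $1/z$. Indeed, on $\Re t\ge\eta/2$ it equals $z^*$, and we use \eqref{eq:zstar} and the fact that $1/\Gamma$ has order one. On $0\le\Re t\le\eta/2$ it equals $z(-t)\Pi(t)$, where $z(-t)$ is bounded and $\Pi$ has exponential type.

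Thus $f$ is moderate on the whole plane. By Hadamard's theorem and $f(0)=1$, we have $f(t)=e^{\kappa t}$ for a constant $\kappa$. Finally
$$\kappa=z'(0)-G'(0)=B\,\E\log|\sqrt2\,\Nc|-\frac B2\,\Gamma'(1)=0,$$
as one sees by differentiating \eqref{eq:rankone} at $s=0$. Hence $z=G$, and $t=1$ gives Theorem \ref{thm:MMO}. \qed

\section{Proof of Theorem \ref{thm:nogo} via the Toda flow}\label{sec:toda}

We compare the probabilities that the two laws give to nearly degenerate spectra.

\medskip
{\bf Notations.}
Let $\vartheta$ be the Cartan involution. The scalar product of $\mathfrak p$ comes from the invariant form extending that of $V$. Write $E_\alpha=e_\alpha+f_\alpha$ with $e_\alpha\in\mathfrak g_\alpha$ and $f_\alpha=-\vartheta e_\alpha$, so that $[e_\alpha,f_\alpha]=\alpha/2$. For a positive root $\alpha=\sum_im_i(\alpha)\alpha_i$, put $b^\alpha=\prod_ib_i^{m_i(\alpha)}$. The highest root $\theta$ satisfies $m_i(\alpha)\le m_i(\theta)$ for all $i$ and $\alpha$. We recall that $\lambda:\mathfrak p\to\overline{C_+}$ is $1$-Lipschitz and preserves norms.

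\subsection{A normal form near diagonal matrices}

\begin{proposition}\label{prop:normal}
Let $p_0\in V$ and $R'_+=\{\alpha\in R_+:\alpha(p_0)=0\}$. There are analytic functions $\tilde p(p,b)\in V$ and $y_\alpha(p,b)\in\R$ near $(p_0,0)$, with $\tilde p(p,0)=p$, such that $X(p,b)$ is $K$-conjugate to
$$\tilde p+\sum_{\alpha\in R'_+}b^\alpha y_\alpha E_\alpha .$$
If $R'_+=\{\alpha\}$, then $y_\alpha(p_0,0)\ne0$.
\end{proposition}

\begin{proof}
Write $\mathfrak g=\mathfrak m\oplus\mathfrak l$, the image and the kernel of $\ad p_0$. The map $(A,Y)\mapsto e^{\ad A}Y$ from $\mathfrak m\times\mathfrak l$ to $\mathfrak g$ is a local analytic diffeomorphism at $(0,p_0)$. Let $X\mapsto(A(X),Y(X))$ be its inverse. By local uniqueness, it commutes with $e^{\ad a}$ for small $a\in V$, and it sends $-\vartheta X$ to $(\vartheta A,-\vartheta Y)$. So $X\in\mathfrak p$ implies $A\in\mathfrak k$ and $Y\in\mathfrak p\cap\mathfrak l$.

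Apply $Y$ to $p+\sum_i(b_ie_{\alpha_i}+b'_if_{\alpha_i})$ and expand in powers of $b,b'$. Equivariance under $e^{\ad a}$ shows that the $V$-component depends only on $p$ and the products $b_ib_i'$. It also shows that the coefficients of $e_\alpha$ and $f_\alpha$ are functions of this kind multiplied by $b^\alpha$ and $(b')^\alpha$ respectively. Setting $b'=b$ gives the first claim.

Suppose that $R'_+=\{\alpha\}$ and $y_\alpha(p_0,0)=0$. Setting $p=p_0$ and $b'=0$ shows that $p_0+e$ is conjugate to $p_0$, where $e=\sum b_ie_{\alpha_i}$ with small $b_i>0$. The centralizer of $p_0$ has dimension $r+2$. On the other hand, $p_0+e$ is conjugate to a multiple of $\eps p_0+e$ for every $\eps>0$. The principal nilpotent $e$ has a centralizer of dimension $r$ \cite{Ko}. By semicontinuity, the centralizer of $p_0+e$ has dimension at most $r$, a contradiction.
\end{proof}

Near $(p_0,0)$ we may use $(\tilde p,b)$ as coordinates. In these coordinates the law $\P$ of Theorem \ref{thm:nogo} has a density bounded above and below by positive multiples of $\prod b_i^{s_i-1}$.

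\subsection{Constraints on the degrees of freedom}
From now on, assume that $\lambda(X)$ has law $\mu_\beta(\,\cdot\mid C_+)$.

\begin{proposition}\label{prop:lower}
Let $R'_+$ be as in Proposition \ref{prop:normal}. If $m_j(\alpha)\ge d>0$ for all $\alpha\in R'_+$, then $s_j\ge d\,\beta\,|R'_+|$.
\end{proposition}

\begin{proof}
Let $F=(R'_+)^\perp$ have codimension $l$. For small fixed $\eta$, the event
$$|\tilde p-p_0|<\eta,\qquad\dist(\tilde p,F)<\eps,\qquad b_j<\eps^{1/d},\qquad b_i<\eta\quad(i\neq j)$$
has probability at least a constant times $\eps^{l+s_j/d}$. On this event $b^\alpha=O(\eps)$ for all $\alpha\in R'_+$. Hence $\lambda(X)$ lies in a fixed ball and within $O(\eps)$ of $\bigcup_wwF$. The $\mu_\beta$-measure of that set is $O(\eps^{l+\beta|R'_+|})$. Letting $\eps\to0$ gives the claim.
\end{proof}

\begin{proposition}\label{prop:upper}
There is an index $j$ with $s_j\le\beta\,m_j(\theta)$.
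\end{proposition}

\begin{proof}
Otherwise, choose $\tau>\beta$ with $\tau m_i(\theta)<s_i$ for all $i$. Let $\delta(p,b)$ be the distance from $\lambda(X(p,b))$ to the union of the mirrors. Call a point of $\mathcal T=V\times[0,\infty)^r$ \emph{good} if it has a neighborhood $\mathcal O$ in $\mathcal T$ with
$$\P(\mathcal O\cap\{\delta<\eps\})=O(\eps^{1+\tau}).$$
Good points form an open set. Fix $p_0\in\overline{C_+}$ lying on exactly one mirror.

\emph{The points $(wp_0,0)$ are good.} Let $\alpha$ be the positive root vanishing at $wp_0$, and apply Proposition \ref{prop:normal} there. The subgroup of $K$ generated by $e_\alpha-f_\alpha$ rotates the plane $\Span(\alpha,E_\alpha)$ and fixes $\alpha^\perp\subset V$. So near $(wp_0,0)$,
$$\delta^2=\tfrac12\alpha(\tilde p)^2+(b^\alpha y_\alpha)^2,$$
with $y_\alpha$ bounded away from zero. Thus $\delta<\eps$ forces $|\alpha(\tilde p)|<A\eps$ and $b^\alpha<A\eps$ for a constant $A$. The first condition contributes a factor $O(\eps)$. The second contributes at most
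$$(A\eps)^\tau\int_{[0,1]^r}\prod_ib_i^{s_i-1-\tau m_i(\alpha)}\,db=O(\eps^\tau).$$

\emph{The Toda flow preserves goodness.} The flow is
$$\dot p=\sum_ib_i^2\alpha_i,\qquad\dot b_i=-\alpha_i(p)\,b_i,$$
that is, $\dot X=[\sum_ib_i(e_{\alpha_i}-f_{\alpha_i}),X]$. It preserves $\lambda(X)$, so it is complete on $\mathcal T$ and preserves $\delta$. It is divergence free in the variables $(p,\log b)$, so it preserves $dp\prod db_i/b_i$. Its time-$t$ map multiplies each $b_i$ by a positive continuous function on $\mathcal T$. Hence this map and its inverse change $\P$ by locally bounded factors.

\emph{Every point with $\lambda(X)=p_0$ is good.} Let $\rho\in V$ satisfy $\alpha_i(\rho)=1$ for all $i$. Along an orbit, $\langle\rho,p\rangle$ is bounded and has derivative $\sum b_i^2$. So $b\to0$ along a sequence of times, and the orbit accumulates at some $(wp_0,0)$. It therefore meets the open set of good points, and all its points are good.

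The map $(p,b)\mapsto\lambda(X)$ is continuous and proper. Consequently, for a small ball $\mathcal B$ centered at $p_0$, finitely many of the neighborhoods $\mathcal O$ cover $\{\lambda(X)\in\mathcal B\}$. This gives $\P(\lambda(X)\in\mathcal B,\ \delta<\eps)=O(\eps^{1+\tau})$. Under $\mu_\beta(\,\cdot\mid C_+)$ the same probability is of exact order $\eps^{1+\beta}$, which contradicts $\tau>\beta$.
\end{proof}

\subsection{Counting roots}
Take $j$ as in Proposition \ref{prop:upper}. Put $m=m_j(\theta)$, and call $m_j(\alpha)$ the degree of $\alpha$. The plane spanned by two distinct positive roots meets $R$ in a system of type $A_1\times A_1$ or $A_2$. Its positive part is the set $R'_+$ of a generic $p_0$ orthogonal to the plane. Since $s_j\le\beta m$, Proposition \ref{prop:lower} excludes both of the following:
\begin{enumerate}[(a)]
\item two orthogonal positive roots, each of degree greater than $m/2$;
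\item two positive roots $\alpha$ and $\theta-\alpha$, each of degree $m/2$.
\end{enumerate}
Indeed, (a) would give $s_j>\beta m$, and (b) would give $s_j\geq3\beta m/2$.

Let $h$ be the Coxeter number. We have $\sum_\alpha\langle\alpha,\theta\rangle=2\langle\rho,\theta\rangle=2(h-1)$, and $\langle\alpha,\theta\rangle\in\{0,1\}$ for positive $\alpha\neq\theta$. So exactly $2h-4$ positive roots satisfy $\langle\alpha,\theta\rangle=1$. They form $h-2$ pairs $\{\alpha,\theta-\alpha\}$. By (b), each pair contains a root of degree greater than $m/2$. Together with $\theta$, we obtain $h-1$ such roots.

By (a), no two of these roots are orthogonal. No two have scalar product $-1$, since their sum would be a root of degree greater than $m$. Their Gram matrix thus has $2$ on the diagonal and $1$ elsewhere. It is invertible, so $h-1\le r$. But $h-1$ equals $2r-3$, $11$, $17$ and $29$ for $D_r$, $E_6$, $E_7$ and $E_8$, and exceeds $r$ in each case. This contradiction proves Theorem \ref{thm:nogo}. \qed

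\end{document}
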